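# Charge Fluctuations in the Two-Dimensional One-Component Plasma at Strong Coupling

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the low temperature behavior of the charge variance per unit perimeter, $\kappa$, in the two-dimensional one-component plasma (OCP). Levesque, Weis and Lebowitz found by simulation that $\kappa$ saturates, as the coupling $\Gamma$ grows, at or near the value $\kappa_\triangle$ of a rigid triangular lattice. We prove that the limit is exactly $\kappa_\triangle$ and obtain the next term: $\kappa=\kappa_\triangle+\kappa_1/\Gamma+O(\Gamma^{-1-\gamma})$, where $\gamma>0$ and $\kappa_1>0$ is an explicit integral over the Brillouin zone. This holds in every infinite volume limit of the periodic plasma and for regions of any shape, after the customary average over size and orientation. The proof uses the recently established universal optimality of the triangular lattice. It assumes neither long range order nor decay of correlations.

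## I. INTRODUCTION

In an equilibrium Coulomb system each charge carries a screening cloud. A large region $\Lambda$ acquires a net charge only through the clouds cut by its boundary, so the variance of this charge should be proportional to $|\partial\Lambda|$ [1], [2].

To define the coefficient, let $\mu$ be a translation invariant random configuration of unit charges in the plane, with density one. Its structure measure $S$ is given by
$$\operatorname{Var}\int f\,d\mu=\int|\hat f|^2\,dS,\qquad \hat f(k)=\int f(x)e^{-ik\cdot x}dx. \tag{1}$$
For a crystal the ratio of variance to perimeter oscillates with the size and orientation of the region. As usual [3], we therefore average over both:
$$\kappa_\Lambda(R)=\frac1R\int_0^R dr\int_{SO(2)}dO\ \frac{\operatorname{Var}\mu(rO\Lambda)}{r|\partial\Lambda|}. \tag{2}$$
Here $\Lambda$ is a bounded Lipschitz domain and $dO$ has total mass one. Inserting (1) and using polar coordinates gives
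$$\kappa_\Lambda(R)=\int\frac{2\,m_\Lambda(R|k|)}{|k|^3}\,dS,\qquad m_\Lambda(t)=\frac1{4\pi t|\partial\Lambda|}\int_{|k|\le t}|k|^2|\hat 1_\Lambda|^2dk. \tag{3}$$
Beretti and Gennaioli [4] showed that $m_\Lambda(t)\to1$ as $t\to\infty$. In particular $m_\Lambda$ is bounded. The surface coefficient is thus
$$\kappa=\lim_{R\to\infty}\kappa_\Lambda(R)=2\int|k|^{-3}dS \tag{4}$$
whenever the integral is finite. The Coulomb energy has weight $|k|^{-2}$, so a bound on the energy does not control $\kappa$.

## II. PARTICLE FLUCTUATIONS IN THE STRONGLY COUPLED OCP

The OCP consists of unit charges with pair potential $-\log r$ in a fixed neutralizing background, at inverse temperature $\Gamma$. Its coefficient $\kappa$ is known exactly at $\Gamma=2$ [5]. Levesque, Weis and Lebowitz [6] measured it for $\Gamma\le140$. In their units, $\hat\kappa=\kappa/\sqrt\pi$, they found a plateau at $0.042\pm0.002$. The triangular lattice gives $0.0404$ and the square lattice $0.0411$. Their data therefore leave open both the exact limit and the rate of approach.

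Later rigorous work at general $\Gamma$ concerns the order of growth of the variance. Leblé [7] proved that it is $o(R^2)$ in disks of radius $R$. Bounds of the order of the perimeter were obtained, in various settings, by Lachièze-Rey [8] and by Boursier and Leblé [9].

At zero temperature, the Cohn–Kumar conjecture [10] that the triangular lattice is universally optimal now has a computer-assisted proof [11]; see also [12]. Muratov and Simon [13] have announced rigidity estimates for the Coulomb ground state. Universal optimality gives $\kappa\ge\kappa_\triangle$ at once, see (13) below. To our knowledge, no upper bound tending to $\kappa_\triangle$ as $\Gamma\to\infty$ has been proved.

Let $\mathcal T$ be the triangular lattice of density one, with spacing $d=(2/\sqrt3)^{1/2}$. The shortest nonzero vectors of its reciprocal lattice $\mathcal T^*$ have length $2\pi d>6$. We write $\langle\cdot\rangle$ for the average over $q$ in the Brillouin zone. With $G_\alpha(x)=e^{-\alpha|x|^2}$, define the $2\times2$ matrices
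$$D_\alpha(q)=\sum_{v\in\mathcal T}(1-\cos q\cdot v)\,\nabla^2G_\alpha(v), \tag{5}$$
$$D=\int_0^\infty D_\alpha\,\frac{d\alpha}{2\alpha},\qquad \widetilde D=\pi^{-3/2}\int_0^\infty D_\alpha\,\frac{d\alpha}{\alpha^{3/2}} . \tag{6}$$
Then $D$ is the phonon matrix of the Coulomb crystal, whose harmonic theory goes back to [14], and $\widetilde D$ is that of the pair potential $-2r/\pi$. Put
$$\kappa_\triangle=2\sum_{p\in\mathcal T^*\setminus0}|p|^{-3},\qquad \kappa_1=\tfrac12\big\langle\operatorname{tr}\widetilde DD^{-1}\big\rangle . \tag{7}$$

**Theorem.** *We have $0<\kappa_1<\infty$, and there are absolute constants $\Gamma_0$ and $C$ with the following property. Let $\Gamma\ge\Gamma_0$, and take any infinite volume limit of the OCP on square tori. For every bounded Lipschitz domain $\Lambda$, the limit $\kappa=\lim_{R\to\infty}\kappa_\Lambda(R)$ exists, is independent of $\Lambda$, and satisfies*
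$$\Big|\kappa-\kappa_\triangle-\frac{\kappa_1}{\Gamma}\Big|\le C\,\Gamma^{-1-\gamma},\qquad\gamma=10^{-4}. \tag{8}$$

There are two obstacles to a proof. Defects of density $1/\Gamma$ would change $\kappa_1$, so a plain expansion about the lattice is not enough. We handle this by an entropy estimate in Sec. IV.C. In addition, long waves of negligible energy could dominate (4). We exclude this in Sec. IV.D by using the balance of forces.

## III. MODEL AND PRELIMINARY ESTIMATES

### A. The periodic plasma

Place $N$ particles $X=(x_1,\dots,x_N)$ on $\Omega=\mathbb R^2/L\mathbb Z^2$, with $L=\sqrt N$. Let $g$ be the zero mean solution of $-\Delta g=2\pi(\delta-1/N)$ on $\Omega$. The Gibbs measure has density proportional to $e^{-\Gamma H}$, where $H=\sum_{i<j}g(x_i-x_j)$.

We identify $X$ with its periodic extension $\mu$ to the plane. Sums over $x$ or $y$ run over the points of $\mu$. We set $\nu=\mu-1$ and $\Phi=\sum_jg(\cdot-x_j)$, so that $\Delta\Phi=-2\pi\nu$. The structure measure is $S=\mathbb ES_X$, where $S_X$ gives mass $|N^{-1}\sum_je^{ik\cdot x_j}|^2$ to each nonzero $k\in(2\pi/L)\mathbb Z^2$. An infinite volume limit is a weak limit of the law of $\mu$ along a sequence $N\to\infty$.

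Throughout, $\Gamma$ is large and $N\ge N_0(\Gamma)$. Constants $C,c>0$ depend only on their subscripts. We write $B_r$ for the disk of radius $r$ about the origin, and $\|\cdot\|_n$ for the $L^n$ norm of a random variable. By translation invariance, the expectation of a sum over the particles in a set equals the area of the set times the expectation seen from $x_1$.

### B. Gaussian energies

We take the following result from [11, Lemma 6.2], without re-verifying its computer-assisted proof. The form stated here is recorded in [12, Proposition 4.1, and Steps 1–3 of the proof of Lemma 4.2].

**Universal optimality.** *For each $\alpha>0$ there is a real radial Schwartz function $f_\alpha$ with*
$$f_\alpha\le G_\alpha,\qquad \hat f_\alpha\ge0,\qquad \hat f_\alpha(0)-f_\alpha(0)=\sum_{v\in\mathcal T\setminus0}G_\alpha(v). \tag{9}$$
*For $\alpha\ge\pi$, moreover, $\hat f_\alpha>0$ on $|k|<2\pi d$, and $(G_\alpha-f_\alpha)(x)/(|x|-d)^2$ extends to a continuous function which is strictly positive on $|x|\le d$.*

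Define the excess Gaussian energy
$$U_\alpha(X)=\frac1{2N}\sum_{i}\sum_{y\ne x_i}G_\alpha(x_i-y)-\frac12\sum_{v\in\mathcal T\setminus0}G_\alpha(v)=\frac12\int\hat G_\alpha\,d(S_X-S_\triangle). \tag{10}$$
Here $\hat G_\alpha=(\pi/\alpha)e^{-|k|^2/4\alpha}$, and $S_\triangle$ is counting measure on $\mathcal T^*\setminus0$. Poisson summation and (9) give
$$2U_\alpha=\frac1N\sum_i\sum_{y\neq x_i}(G_\alpha-f_\alpha)(x_i-y)+\int\hat f_\alpha\,dS_X\ \ge0 . \tag{11}$$
The same holds on any flat torus of area $N$. By continuity, $U_\alpha\ge0$ also when points coincide.

For a lattice $\mathcal L$, let $\Theta_{\mathcal L}(\alpha)=\sum_{v\in\mathcal L}G_\alpha(v)-\pi/(\alpha\operatorname{covol}\mathcal L)$. Since $\int_0^\infty\hat G_\alpha\,d\alpha/2\alpha=2\pi/|k|^2$, we have, as in [15],
$$W:=\int_0^\infty U_\alpha\frac{d\alpha}{2\alpha}=\frac HN+c_N,\qquad c_N=\int_0^\infty(\Theta_{L\mathbb Z^2}-\Theta_{\mathcal T})\frac{d\alpha}{4\alpha}=O(\log N). \tag{12}$$
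Write $u(\alpha)=\mathbb EU_\alpha\ge0$ and $\overline W=\mathbb EW$. Since $\int_0^\infty\hat G_\alpha\,\alpha^{-3/2}d\alpha=4\pi^{3/2}/|k|^3$, we also have
$$\kappa^{(N)}:=2\int|k|^{-3}dS=\kappa_\triangle+\pi^{-3/2}\int_0^\infty u(\alpha)\frac{d\alpha}{\alpha^{3/2}}. \tag{13}$$
The harmonic prediction for $\Gamma u(\alpha)$ is $u_1(\alpha)=\frac12\langle\operatorname{tr}D_\alpha D^{-1}\rangle$. By (6),
$$\int_0^\infty u_1\frac{d\alpha}{2\alpha}=1,\qquad \kappa_1=\pi^{-3/2}\int_0^\infty u_1\frac{d\alpha}{\alpha^{3/2}}. \tag{14}$$

### C. Phonons

**Lemma 1.** *For $q\neq0$ in the first Brillouin zone, $D_\alpha(q)\ge0$ and $c|q|^2\le D(q)\le C$. Moreover,*
$$\langle\operatorname{tr}D_\alpha\rangle+u_1(\alpha)\le C\min(\alpha,e^{-\alpha}).$$
*In particular $0<\kappa_1<\infty$.*

*Proof.* Apply (11) to small plane wave displacements of $\mathcal T$ with $q\in\mathbb Q\mathcal T^*$. This gives $D_\alpha(q)\ge0$ for such $q$, and by continuity for all $q$.

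We have $\nabla^2G_\alpha(v)=(4\alpha^2v\otimes v-2\alpha I)G_\alpha(v)$. Take three shortest lattice vectors $v_j$ with sum zero, and consider the distances of the numbers $q\cdot v_j$ from $2\pi\mathbb Z$. The largest is at least $c|q|$, and the second largest is at least half the largest. Hence
$$\sum_j(1-\cos q\cdot v_j)\,v_j\otimes v_j\ge c|q|^2 .$$
For large $\alpha$ the remaining terms of (5) are $O(|q|^2\alpha e^{-\alpha d^2})$, so $D_\alpha\ge c\alpha^2e^{-\alpha d^2}|q|^2$. Therefore $D\ge c|q|^2$.

For $\alpha\ge1$, (5) gives $D_\alpha\le Ce^{-\alpha}|q|^2$. For $\alpha\le1$ use Poisson summation:
$$D_\alpha(q)=\sum_{p\in\mathcal T^*}[K(p+q)-K(p)],\qquad K(k)=\hat G_\alpha(k)\,k\otimes k .$$
Pair $p$ with $-p$, and note that $|p+tq|\ge|p|/2$ for $|t|\le1$. This yields
$$D_\alpha(q)=\hat G_\alpha(q)\,q\otimes q+O(|q|^2e^{-c/\alpha}). \tag{15}$$
Integrating in $\alpha$ gives $D\le C$ and $D\ge c\,q\otimes q/|q|^2-C|q|^2$. Together with $D\ge c|q|^2$, the latter gives $q\otimes q\le C|q|^2D$. Thus
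$$D_\alpha\le C\big(|q|^2\hat G_\alpha(q)+e^{-c/\alpha}\big)D\qquad(\alpha\le1).$$
Averaging over $q$ proves the stated bounds, and (14) gives the claim on $\kappa_1$. ∎

### D. Moments of the density and the field

Fix a smooth radial function $0\le\theta\le1$, equal to $1$ on $B_1$ and to $0$ outside $B_2$. Let $\vartheta$ be the function with $\hat\vartheta=\theta$. Put
$$w(x)=(1+|x|)^{-3},\qquad\mathcal N=w*\mu,\qquad F=\vartheta*\nabla\Phi .$$

**Lemma 2.** *For every $n\ge1$, $\|\mathcal N(0)\|_n+\|\mathcal N(x_1)\|_n+\|F(0)\|_n\le C_n$.*

*Proof.* We first move one particle, as in Thoma's isotropic averaging [16]. Let $\phi(z)=\sum_{j\ge2}g(x_1+z-x_j)$. The change of variables $x_1\to x_1+z$ gives $\mathbb Ee^{\Gamma(\phi(0)-\phi(z))}=1$. Hence $\mathbb Ee^{\phi(0)-\phi(z)}\le1$.

On $B_2$, the function $\phi$ is the sum of three terms: the harmonic extension $\tilde\phi$ of its boundary values, the Green potential of the other particles in the disk, and $-\frac\pi2(1-\frac1N)(4-|z|^2)$. Jensen's inequality for harmonic measure therefore gives
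$$\mathbb E\exp\Big(\sum_{j\ge2}\log_+\frac2{|x_j-x_1|}+\tilde\phi(0)-\tilde\phi(z)\Big)\le e^{2\pi},\qquad z\in B_2 . \tag{16}$$

At $z=0$, this bounds all moments of $\mu(x_1+B_1)$. The claims on $\mathcal N$ then follow from
$$\mathbb E\mu(B_{1/2})^{n+1}\le C\,\mathbb E\mu(x_1+B_1)^n,\qquad \|\mathcal N(0)\|_n\le C\|\mu(B_{1/2})\|_n,\qquad \mathbb E\mathcal N(x_1)^n\le C_n\mathbb E\mathcal N(0)^{n+1}.$$

Inequality (16) also bounds the moments of $(\tilde\phi(0)-\tilde\phi(z))_+$. The function $\tilde\phi(0)-\tilde\phi$ has mean zero on the circle $|z|=3/2$, so its $L^1$ norm there has bounded moments. By harmonicity, so does $\sup_{B_1}|\nabla\tilde\phi|$.

Let $\chi_0$ be a smooth radial probability density supported in $B_{1/2}$. Set $E=\chi_0*\nabla\Phi$ and $\rho=\chi_0*\mu$. On $x_1+B_{1/2}$, the decomposition of $\phi$ gives
$$|E|+\rho\le\sup_{B_1}|\nabla\tilde\phi|+C\mathcal N(x_1).$$
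Writing one factor $\rho$ as a sum over particles, we obtain $\mathbb E[|E(0)|^n\rho(0)^2]\le C_n$.

It remains to remove the factor $\rho^2$. We have $\operatorname{div}E=2\pi(1-\rho)$ and $\Delta E=-2\pi\nabla\rho$. Multiply the second equation by $|E|^nE$, with $n$ even, and integrate by parts. Cauchy–Schwarz gives
$$\int_\Omega|E|^n|\nabla E|^2\le C_n\int_\Omega|E|^n\rho^2 .$$
Since $1\le2\rho^2+C|\nabla E|^2$, it follows that $\mathbb E|E(0)|^n\le C_n$. Finally, $\hat\chi_0>0$ for $|k|\le2$, so $F$ is the convolution of $E$ with a Schwartz function. ∎

## IV. RESULTS

### A. Free energy

Let $h$ denote differential entropy, and let $s=N^{-1}(h(X)-\log N!)$ be the entropy per particle.

**Lemma 3.** *We have*
$$\Gamma\overline W-s\le\log\frac\Gamma{2\pi}+\frac12\langle\log\det D\rangle+C\Gamma^{-1/20}. \tag{17}$$
*Consequently $\overline W\le C\Gamma^{-1}\log\Gamma$.*

*Proof.* The left side equals $-N^{-1}\log Z$, where $Z=\frac1{N!}\int e^{-\Gamma NW}dX$.

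Choose $v_1,v_2\in\mathcal T$ within distance $1$ of $(L-3)e_1$ and $(L-3)e_2$, and define a linear map $M$ by $Mv_j=Le_j$. Then $M=I+O(1/L)$. The lattice $M\mathcal T$ is periodic on $\Omega$, where it has $N'$ sites with $0\le N-N'\le CL$.

Integrate out $N-N'$ particles, using Jensen's inequality and $\int g=0$. If $H'$ is the energy of the remaining particles, this gives
$$Z\ge\frac{e^{-\Gamma Nc_N}}{N'!}\int e^{-\Gamma H'} .$$
As in (12),
$$\frac{H'(M\mathcal T)}{N'}+c_N=\int_0^\infty(\Theta_{M\mathcal T}-\Theta_{\mathcal T})\frac{d\alpha}{4\alpha}\longrightarrow0 .$$
Hence $H'(M\mathcal T)+Nc_N=o(N)$.

Restrict the integral to the $N'!$ labellings of the configurations $M\mathcal T+a$ in which every coordinate of $a$ has modulus at most $\Gamma^{-2/5}$. The gradient of $H'$ vanishes at $a=0$ by inversion symmetry, and $|\nabla^3g(x)|\le C|x|^{-3}$ on $\Omega$. Let $J$ be the Hessian at $a=0$ and let $m_0=\Gamma^{-1/10}$. Then
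$$H'(M\mathcal T+a)\le H'(M\mathcal T)+\tfrac12a\cdot(|J|+m_0)a+CN\Gamma^{-6/5}.$$

Consider the Gaussian law with covariance $[\Gamma(|J|+m_0)]^{-1}$. Each coordinate has variance at most $\Gamma^{-9/10}$. Šidák's inequality [17] says that a centered Gaussian vector lies in a symmetric coordinate box with probability at least the product of the marginal probabilities. Our restriction therefore costs at most a factor $e^{-CN/\Gamma}$, and
$$-\frac1N\log Z\le\log\frac\Gamma{2\pi}+\frac1{2N}\log\det(|J|+m_0)+C\Gamma^{-1/5}+o(1).$$

Plane waves reduce $J$ to the matrices $D(q)$ of the lattice $M\mathcal T$. By (5) and (15) for that lattice, these are uniformly bounded, and they converge to $D(q)$ locally uniformly off $\mathcal T^*$. Hence
$$N^{-1}\log\det(|J|+m_0)\to\langle\log\det(D+m_0)\rangle .$$
By Lemma 1, the limit is at most $\langle\log\det D\rangle+Cm_0\log(1/m_0)$. This proves (17). The last claim follows because $s\le N^{-1}\log(N^N/N!)\le1$. ∎

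### B. Local order

A *crystal* is an image of $\mathcal T$ under a rigid motion. Let $\varrho_R(z)$ be the infimum of the numbers $\varepsilon\le1/10$ such that $\mu$ coincides on $z+B_R$ with a crystal whose sites have each been moved by at most $\varepsilon$. If there is no such number, put $\varrho_R(z)=1/10$. We write $\varrho_R=\varrho_R(0)$.

**Proposition 4.** *We have $S(B_2)\le C\overline W$, and $\mathbb E\varrho_R^2\le CR^6\,\overline W$ for $R\ge10$.*

*Proof. Step 1: consequences of (11).* For each $\alpha\in[\pi,2\pi]$ there is an $\eta\in(0,1/100)$ such that $\hat f_\alpha\ge\eta$ on $B_2$ and
$$G_\alpha-f_\alpha\ge\eta\,Q,\qquad Q(x)=(|x|-d)^2\,1_{|x|<d+\eta}.$$
By countable subadditivity, one value of $\eta$ works on a set of $\alpha$ of positive outer measure. Fix this value. By (12) and Markov's inequality, the set contains an $\alpha$ with $u(\alpha)\le C\overline W$. Then (11) gives
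$$\mathbb E\sum_{y\ne x_1}Q(x_1-y)+S(B_2)\le C\overline W. \tag{18}$$

Fix also a radial Schwartz probability density $\chi$ with $\hat\chi$ supported in $B_2$.

*Step 2: a rigidity statement.* Suppose that a configuration $\mu$ in the plane has all its pair distances in $\{d\}\cup[d+\eta,\infty)$, and that $\chi*\mu=1$. We claim that it is a crystal.

Call a particle defective if fewer than six particles lie at distance $d$ from it. Let $V_x$ be the part of the Voronoi cell of $x$ within distance $4$ of $x$. Fejes Tóth's inequality [18] says that every Voronoi cell of a packing of disks of diameter $d$ has area at least $1$, with equality only for the circumscribed regular hexagon. If the cell reaches distance $4$, then $|V_x|>2$ by convexity.

The admissible configurations with a defective particle at the origin form a compact set, because distances in $(d,d+\eta)$ are excluded. Hence $|V_x|\ge1+c$ for every defective $x$.

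Let $\psi=\chi*e^{-\sqrt{1+|x|^2}}$, so that $|\nabla\psi|+|\nabla^2\psi|\le C\psi$, and put $\psi_r=\psi(\cdot/r)$. The Fourier transform of $\mu-1$ vanishes near the origin. For large $r$, therefore,
$$\sum_x\psi_r(x)=\int\psi_r\ge\sum_x\int_{V_x}\psi_r\ge(1-Cr^{-2})\sum_x\psi_r(x)+\frac c2\sum_{x\ \rm defective}\psi_r(x).$$
In the last step, the linear Taylor term vanishes on each regular hexagon. Since $\int\psi_r=Cr^2$, letting $r\to\infty$ shows that there are only finitely many defective particles.

Outside a large disk, each particle and its six neighbors determine a crystal, and neighboring particles determine the same one. The sites of a crystal outside a disk form a connected graph, and they leave no room for other particles. So $\mu$ differs from a crystal by a compactly supported measure. The Fourier transform of this difference is entire and vanishes near the origin, so it is zero. This last argument is the one behind the rigidity of stealthy processes in [19].

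*Step 3: compactness.* Let
$$\mathcal D(\mu)=\sum_{x\ne y}w(x)Q(x-y)+\int w\,|\chi*\nu|^2dx .$$
By (18), $\mathbb E\mathcal D\le C\overline W$.

Suppose that $\mathcal D(\mu_j)\to0$. Since $\chi*w\ge cw$, the integrals $\int w\,d\mu_j$ are bounded. A subsequence therefore converges vaguely and against Schwartz functions. Its limit satisfies the hypotheses of Step 2, so it is a crystal. It follows that $\mathcal D\ge c$ whenever $\varrho_{10}\ge\eta/4$. Consequently
$$\mathbb P(\varrho_{10}\ge\eta/4)\le C\overline W. \tag{19}$$

*Step 4: larger disks.* Suppose that $\varrho_{10}(z)<\eta/4$ for all $z\in\mathbb Z^2\cap B_{4R}$. By (19), this fails with probability at most $CR^2\overline W$. Join the particles at distance less than $d+\eta$. Throughout $B_{3R}$, the resulting graph is locally that of $\mathcal T$. Its bond lengths there differ from $d$ by at most $\beta$, where
$$\beta^2=\sum_{x\in B_{4R}}\sum_{y\ne x}Q(x-y).$$

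The lattice hexagon with $\lceil2R\rceil$ bonds per side is simply connected. We can therefore map it into this graph by placing one central triangle near the origin and continuing across edges. Each crossing turns the bond directions by $O(\beta)$, so the map is within $CR^2\beta$ of a rigid motion.

If $CR^2\beta<1/10$, the map is injective and leaves no room for another particle in $B_R$. Otherwise we use $\varrho_R\le1/10$. In both cases $\varrho_R\le CR^2\beta$. Finally, (18) gives $\mathbb E\beta^2\le CR^2\overline W$. ∎

### C. Entropy and pair correlations

For a measurable weight $\omega:(0,\infty)\to[\frac12,\frac32]$, put
$$\overline W_\omega=\int_0^\infty\omega\,u\,\frac{d\alpha}{2\alpha},\qquad D_\omega=\int_0^\infty\omega\,D_\alpha\,\frac{d\alpha}{2\alpha}.$$

**Proposition 5.** *Let $\ell=\Gamma^{1/2000}$. Uniformly in $\omega$,*
$$s\le\Gamma\overline W_\omega-\log\frac\Gamma{2\pi}-\frac12\langle\log\det D_\omega\rangle+\frac C\ell . \tag{20}$$

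We will observe the configuration through Gaussian noise slightly larger than the thermal displacements. Such decompositions are familiar from stochastic localization [20]. The point here is that the conditional mean of the configuration is again a configuration, so (11) applies to it. The energy of defects and strains can then be discarded with the correct sign.

*Proof.* We use the parameters
$$\sigma^2=\ell^8/\Gamma,\qquad m=\ell^{-9},\qquad b=\ell^{10},\qquad R=\ell^{120},\qquad\varepsilon=\Gamma^{-1/4}.$$
Let $a\in\mathbb R^{2N}$ be a centered Gaussian vector with covariance $\sigma^2I$, independent of $X$. Put
$$Y=X-a\in\Omega^N,\qquad\bar a=\mathbb E[a\mid Y],\qquad\xi=a-\bar a .$$
Each of $a_i$, $\bar a_i$ and $\xi_i$ has $L^n$ norm at most $C_n\sigma$.

Let $\mathcal N_i\ge1$ be the value of $\mathcal N$ at $y_i$ for the configuration $Y$. It has bounded moments. This follows from Lemma 2, the inequality $w(x+z)\le w(x)(1+|z|)^3$, and Minkowski's inequality conditionally on $X$.

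The chain rule for entropy gives
$$h(X)+N\log(2\pi e\sigma^2)=h(Y)+h(\xi\mid Y). \tag{21}$$

*Step 1: the entropy of $Y$.* Divide $\Omega$ into equal squares of side between $\ell$ and $2\ell$. Call a square regular if $\varrho_{3\ell}<\varepsilon$ at its center and no particle of $X$ lies within $10\varepsilon$ of its boundary. By Lemma 3 and Proposition 4, a square is irregular with probability at most
$$C\ell^6\Gamma^{-1/2}\log\Gamma+C\ell\varepsilon\le C\ell^{-4}.$$

We define a discrete approximation $X^\circ$ of $X$. For each square, fix at most $C\Gamma^4$ crystals which approximate every crystal to accuracy $1/\Gamma$ within distance $4\ell$ of the center.

- In a regular square, the particles correspond bijectively to the sites in that square of one of these crystals, with displacements at most $\varrho_{3\ell}+2/\Gamma$. Move them to these sites.
- In an irregular square, round each particle to a grid of mesh $1/\Gamma$.

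By Proposition 4,
$$\mathbb E|X-X^\circ|^2\le CN\ell^6\Gamma^{-1}\log\Gamma=CN\sigma^2\ell^{-2}\log\Gamma .$$

The unlabelled points from a regular square can be encoded in $C\log\Gamma$ bits. An irregular square with $n$ particles needs at most $C(1+n)\log\Gamma$ bits. Since $\|n\|_2\le C\ell^2$, the expected cost per square is at most $C\log\Gamma$. Including the labels, the Shannon entropy of $X^\circ$ is at most $\log N!+CN\ell^{-2}\log\Gamma$.

Now $h(Y)$ is at most this Shannon entropy plus $h(Y-X^\circ)$. Projection from $\mathbb R^{2N}$ to the torus does not increase entropy, and Gaussians maximize entropy at a given second moment. Hence
$$h(Y-X^\circ)\le N\log\big(2\pi e\sigma^2(1+C\ell^{-2}\log\Gamma)\big).$$
Together with (21), this gives
$$s\le N^{-1}h(\xi\mid Y)+C/\ell . \tag{22}$$

*Step 2: the energy of $\xi$.* Let
$$V=N\int_{1/b}^b\omega U_\alpha\frac{d\alpha}{2\alpha},\qquad\varphi=\int_{1/b}^b\omega G_\alpha\frac{d\alpha}{2\alpha}.$$
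Up to a constant, $V$ is the energy for the pair potential $\varphi$. Differentiating the Gaussians gives
$$|\nabla^2\varphi(x)|+|\nabla^3\varphi(x)|\le Cb^2(1+|x|)^{-4}. \tag{23}$$

Expand $V(Y+a)$ and $V(Y+\bar a)$ to second order about $Y$. With $t_i=|a_i|+|\bar a_i|$, the remainders are at most $Cb^2\sum_i\mathcal N_i(t_i^3+t_i^6)$. The linear terms have equal expectations. With $\mathcal H=\nabla^2V(Y)$, the expectations of the quadratic terms differ by $\frac12\mathbb E\,\xi\cdot\mathcal H\xi$. Since $V(Y+\bar a)\ge0$ by (11), we obtain
$$N\overline W_\omega\ge\mathbb EV(X)\ge\tfrac12\mathbb E\,\xi\cdot\mathcal H\xi-CNb^2\sigma^3 . \tag{24}$$

*Step 3: replacing $\mathcal H$ by crystal Hessians.* Divide $\Omega$ into equal square blocks of side between $R$ and $2R$. Call a block good if the configuration $Y$ has $\varrho_{3R}<\varepsilon$ at its center, and bad otherwise.

A block is good provided that $X$ has $\varrho_{3R+1}<\varepsilon/2$ there, and that $|a_i|<\varepsilon/2$ whenever $x_i$ or $y_i$ is within $3R+1$ of the center. So a block is bad with probability at most
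$$CR^6\Gamma^{-1/2}\log\Gamma+CR^2e^{-\varepsilon^2/8\sigma^2}\le C/R .$$
Call $i$ exceptional if $y_i$ lies in a bad block or within $\sqrt R$ of a block boundary. Each $y_i$ is uniformly distributed, and the number of particles in a block has $L^2$ norm at most $CR^2$. Hence $i$ is exceptional with probability at most $CR^{-1/2}$.

We define a block diagonal matrix $A$, depending only on $Y$. On bad blocks it is zero. On a good block, match the particles with sites of the approximating crystal, and restrict to those sites the Hessian of the infinite crystal with pair potential $\varphi$. Up to a rotation, that Hessian has symbol
$$D'=\int_{1/b}^b\omega D_\alpha\frac{d\alpha}{2\alpha}\ge0 .$$
Therefore $A\ge0$.

Apply (23) separately to pairs at distance below and above $\sqrt R-1$. This gives
$$\sum_j|(\mathcal H-A)_{ij}|\le Cb^2\mathcal N_i\big(\varepsilon+R^{-1/2}+1_{i\ \rm exceptional}\big).$$
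By symmetry of $\mathcal H-A$ and Hölder's inequality,
$$\mathbb E|\xi\cdot(\mathcal H-A)\xi|\le CNb^2\sigma^2R^{-1/4}.$$
Our parameters satisfy $\Gamma b^2\sigma^2R^{-1/4}=\ell^{-2}$, $\Gamma b^2\sigma^3=\ell^{32}\Gamma^{-1/2}$ and $\Gamma m\sigma^2=\ell^{-1}$. Thus (24) yields
$$\frac\Gamma{2N}\,\mathbb E\,\xi\cdot(A+m)\xi\le\Gamma\overline W_\omega+\frac C\ell . \tag{25}$$

*Step 4: the entropy of $\xi$.* Compare the conditional law of $\xi$ with the centered Gaussian of covariance $[\Gamma(A+m)]^{-1}$. Positivity of relative entropy gives
$$h(\xi\mid Y)\le\frac\Gamma2\mathbb E\,\xi\cdot(A+m)\xi-N\log\frac\Gamma{2\pi}-\frac12\mathbb E\log\det(A+m). \tag{26}$$

Let $K\ge m$ be a bounded operator and $P$ an orthogonal projection of finite rank. On the range of $P$, Jensen's inequality in an eigenbasis of $PKP$ gives $\log\det(PKP)\ge\operatorname{tr}(P\log K)$. Each particle in a good block therefore contributes at least $\langle\log\det(D'+m)\rangle$ to $\log\det(A+m)$. Each of the other particles contributes $2\log m$.

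By Lemma 1, $\langle\operatorname{tr}(D_\omega-D')\rangle\le C/b$. Concavity of $\log\det$ then gives
$$\frac1N\mathbb E\log\det(A+m)\ge\langle\log\det D_\omega\rangle-\frac C{mb}-\frac{C\log\Gamma}{\sqrt R}.$$
Both errors are $O(1/\ell)$. Combining this with (22), (25) and (26) proves (20). ∎

The freedom to choose $\omega$ now identifies the Gaussian averages of the pair correlation function.

**Corollary 6.**
$$\int_0^\infty|\Gamma u(\alpha)-u_1(\alpha)|\,\frac{d\alpha}{2\alpha}\le C\,\Gamma^{-1/4000}. \tag{27}$$

*Proof.* Adding (17) and (20) gives
$$\tfrac12\langle\log\det(D_\omega D^{-1})\rangle\le\Gamma(\overline W_\omega-\overline W)+C/\ell .$$
Take $\omega=1+t\operatorname{sgn}(u_1-\Gamma u)$ with $t=\ell^{-1/2}$. Since $D_\alpha\ge0$, the eigenvalues of $D_\omega D^{-1}$ lie in $[1-t,1+t]$. Using $\log(1+x)\ge x-x^2$ for $|x|\le\frac12$, the left side is at least $\int(\omega-1)u_1\,d\alpha/2\alpha-t^2$. Hence $t$ times the integral in (27) is at most $t^2+C/\ell$. ∎

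### D. Screening of long waves

**Proposition 7.** *For $\epsilon>0$ and $0<\lambda\le\frac12$,*
$$S(|k|\le\lambda)\le C_\epsilon\,\lambda^4\,\Gamma^{-1+\epsilon}. \tag{28}$$

The factor $\lambda^4$ corresponds to the known boundedness of the fluctuations of smooth linear statistics, which was proved using transport and Ward identities [21]. We also need the factor $\Gamma^{-1+\epsilon}$. We gain it because all crystals have the same stress.

*Proof.* We may assume $\lambda\ge2\pi/L$, since otherwise the left side vanishes. Define $\psi$ by $\hat\psi(k)=\theta(k/\lambda)$. Then
$$\vartheta*\psi=\psi,\qquad|\nabla\psi(x)|\le C\lambda^3w(\lambda x).$$
The periodization $f$ of $\psi$ satisfies $\int_\Omega(f^2+|\nabla f|^2)\le C\lambda^2$. We compute the vector $\mathcal Y=\sum_if(x_i)\nabla_iH$ in two ways.

*Step 1: the total force.* Integrate by parts twice. This is legitimate for $\Gamma>2$, since the Gibbs density vanishes to order $\Gamma$ at collisions. We obtain
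$$\mathbb E\Big|\Gamma\mathcal Y-\sum_i\nabla f(x_i)\Big|^2=\Gamma\,\mathbb E\sum_{i<j}\big(f(x_i)-f(x_j)\big)^2\Delta g(x_i-x_j)+\int_\Omega|\nabla f|^2 .$$
Off the origin $\Delta g=2\pi/N$, so the first term on the right is at most $2\pi\Gamma\int_\Omega f^2$. By (1), we also have $\|\sum_i\nabla f(x_i)\|_2^2\le C\lambda^2S(B_2)$. Therefore
$$\|\mathcal Y\|_2\le C\lambda\Gamma^{-1/2}. \tag{29}$$

Define $g_0$ by $\hat g_0=2\pi(1-\theta^2)/|k|^2$. This function is radial, $g_0+\log|x|$ is smooth, and $g_0$ decays rapidly at infinity together with its derivatives. We have
$$\nabla_iH=\sum_{y\ne x_i}\nabla g_0(x_i-y)+(\vartheta*F)(x_i).$$
Write $\mathcal Y=\mathcal Y_{\rm short}+\mathcal Y_{\rm long}$ accordingly.

*Step 2: the short range force.* Symmetrize in the two particles and use $\nabla\psi=\vartheta*\nabla\psi$. This gives $\mathcal Y_{\rm short}=\int T(z)\nabla\psi(z)\,dz$, where
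$$T(z)=\frac12\sum_{x\ne y}\nabla g_0(x-y)\otimes(x-y)\int_0^1\vartheta\big(z-y-t(x-y)\big)\,dt$$
is a smoothed Irving–Kirkwood stress [22].

For a crystal, Poisson summation gives $\sum_y\vartheta(z-y)=1$ for every $z$. Its stress is therefore constant. By sixfold symmetry it equals $\tau I$, with the same number $\tau$ for every crystal.

The summand of $T(0)$ is bounded by $C_n(1+|x|+|y|)^{-n}$ for every $n$. The same bound holds for its gradient when $|x-y|\ge\frac12$. Comparing with the approximating crystal in $B_r$, we get
$$|T(0)-\tau I|\le C_n(\varrho_r+r^{-n})(1+\mathcal N(0))^2,\qquad r\ge10 .$$
Take $r=10\,\Gamma^{\epsilon/10}$ and $n$ large. Lemmas 2 and 3, Proposition 4 and Hölder's inequality give $\|T(0)-\tau I\|_2^2\le C_\epsilon\Gamma^{-1+\epsilon}$. Since $\int\nabla\psi=0$ and $\int|\nabla\psi|\le C\lambda$, Minkowski's inequality yields
$$\|\mathcal Y_{\rm short}\|_2^2\le C_\epsilon\lambda^2\Gamma^{-1+\epsilon}. \tag{30}$$

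*Step 3: the long range force.* Writing $\mu=1+\nu$, we find
$$\mathcal Y_{\rm long}=\int\psi\nabla\Phi+\int\psi\,(\vartheta*\nu)F+\int F(x)\int\vartheta(x-y)\big(\psi(y)-\psi(x)\big)\,d\nu(y)\,dx .$$
In the second term, integrate by parts using
$$-2\pi(\vartheta*\nu)F=\operatorname{div}\big(F\otimes F-\tfrac12|F|^2I\big).$$
In the third term, use $|\psi(y)-\psi(x)|\le C\lambda^3w(\lambda x)(1+|x-y|)^4$. The result is
$$\Big\|\mathcal Y_{\rm long}-\int\psi\nabla\Phi\Big\|_2\le C\lambda\,\Big\||F(0)|\big(1+|F(0)|+\mathcal N(0)\big)\Big\|_2 . \tag{31}$$

To estimate $F$, integrate (10) over $0<\alpha<\alpha_0$, where $\alpha_0=1/\log\Gamma$. Since $u\ge0$,
$$\pi\int|k|^{-2}e^{-|k|^2/4\alpha_0}\,d(S-S_\triangle)\le\overline W .$$
The contribution of $S_\triangle$ is $O(1/\Gamma)$. Use this bound for $|k|^2\le\alpha_0$, and use $S(B_2)\le C\overline W$ on the rest of $B_2$. We obtain
$$\mathbb E|F(0)|^2=4\pi^2\int\theta^2|k|^{-2}dS\le C\Gamma^{-1}\log^2\Gamma .$$
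By Hölder's inequality and Lemma 2, the square of the right side of (31) is at most $C_\epsilon\lambda^2\Gamma^{-1+\epsilon}$.

Combining (29), (30) and (31), we conclude that
$$4\pi^2\int_{|k|\le\lambda}|k|^{-2}dS\le\Big\|\int\psi\nabla\Phi\Big\|_2^2\le C_\epsilon\lambda^2\Gamma^{-1+\epsilon}.$$
This implies (28). ∎

### E. Charge fluctuations

We can now prove the theorem. Let $\alpha\le\frac12$. By (10), $u(\alpha)\le\frac12\int\hat G_\alpha\,dS$. For $|k|\le\frac12$ we apply (28). For $|k|>\frac12$ we use
$$e^{-|k|^2/4\alpha}\le e^{-1/(32\alpha)}e^{-|k|^2/4},\qquad\int e^{-|k|^2/4}dS\le C,$$
where the second bound follows from (1) and Lemma 2. Thus
$$0\le u(\alpha)\le C_\epsilon\,\alpha\,\Gamma^{-1+\epsilon}+Ce^{-c/\alpha}. \tag{32}$$

Split the integrals in (13) and (14) at $\alpha_1=\Gamma^{-1/4000}$. Above $\alpha_1$ use (27). Below $\alpha_1$ use (32) and $u_1\le C\alpha$. This gives
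$$\big|\Gamma(\kappa^{(N)}-\kappa_\triangle)-\kappa_1\big|\le C\alpha_1^{-1/2}\Gamma^{-1/4000}+C_\epsilon\alpha_1^{1/2}\Gamma^\epsilon+C\Gamma e^{-c/\alpha_1}\le C_\epsilon\Gamma^{-1/8000+\epsilon}.$$
With $\epsilon=1/40000$, this is (8) for $\kappa^{(N)}$, for every $N\ge N_0(\Gamma)$.

It remains to pass to infinite volume. Summing (28) over dyadic shells gives $\int_{|k|\le\lambda}|k|^{-3}dS\le C\lambda$. Let $\kappa_\Lambda^{(N)}(R)$ be the quantity (2) for the periodic system. Splitting (3) at $|k|=R^{-1/2}$, we find for $R\ge4$ that
$$|\kappa^{(N)}_\Lambda(R)-\kappa^{(N)}|\le C\sup_{t\ge\sqrt R}|m_\Lambda(t)-1|+C_\Lambda R^{-1/2}. \tag{33}$$
The right side is independent of $N$ and tends to zero as $R\to\infty$.

Take a sequence of $N$ along which the law of $\mu$ converges. The variances in (2) converge, by the moment bounds of Lemma 2. They are uniformly bounded for $r\le R$, and are at most $C_\Lambda r^2$ for small $r$. Dominated convergence therefore gives $\kappa_\Lambda^{(N)}(R)\to\kappa_\Lambda(R)$ for each $R$.

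By (33), $\kappa^{(N)}$ converges along the sequence, and $\kappa_\Lambda(R)$ tends to the same limit as $R\to\infty$. This limit is independent of $\Lambda$ and satisfies (8). ∎

## V. CONCLUDING REMARKS

At unit density, the length associated with charge fluctuations in [6] is $\xi_L=2\kappa$. The theorem gives
$$\xi_L=2\kappa_\triangle+\frac{2\kappa_1}\Gamma+O(\Gamma^{-1-\gamma}).$$
The Debye length $\xi_D=(2\pi\Gamma)^{-1/2}$ thus enters only through the correction $4\pi\kappa_1\xi_D^2$. Since $\kappa_1>0$, the limit is approached strictly from above. For large $\Gamma$ we also have $\kappa(\Gamma')<\kappa(\Gamma)$ whenever $\Gamma'\ge(1+C\Gamma^{-\gamma})\Gamma$. This is an asymptotic form of the monotonicity anticipated in [6].

The published data are compatible with a $1/\Gamma$ law. The central values in Table I of [6] give $\Gamma(\hat\kappa-0.0404)\approx0.17,\ 0.18,\ 0.19,\ 0.19$ at $\Gamma=20,\ 40,\ 60,\ 80$. This comparison is only indicative. We have not evaluated $\kappa_1/\sqrt\pi$ numerically, and our constants $\Gamma_0$ and $C$ are not explicit. We made no attempt to optimize $\gamma$.

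The proof uses crystalline order only up to distances which are a small power of $\Gamma$. The saturation of $\kappa$ therefore holds whether or not the plasma has a freezing transition. We have not treated the spherical geometry used in the simulations, nor the question of whether the average in (2) can be dropped at positive temperature.
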